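# Constant-Depth Gates Can Be Universal on Good Stabilizer Codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** By the Eastin–Knill theorem, the transversal gates of an error-detecting quantum code are never universal, and similar restrictions hold for constant-depth gates on many families of stabilizer codes. In this paper, we show that there is no such restriction in general, even for asymptotically good codes. For every rate below one, we construct explicit qubit stabilizer codes of linear distance, each with two partitions of its qubits into sets of size at most six, such that the gates transversal for one partition or the other are together universal on all logical qubits. No measurements or magic states are used. The proof is an iterative amplification in which products of many codes serve as the inner codes.

## I. Introduction

Products of many codes lie behind much of the recent progress in quantum error correction. Kalachev and Panteleev [1] proved that any number of random codes over a large field is product-expanding, which supplied the local ingredient for almost good quantum locally testable codes [2]. Analogous results for Reed–Solomon codes then led to good quantum locally testable codes [3], [4]. Since then, attention has moved from storing information in good codes to computing with it. There are good codes with transversal non-Clifford gates [5], [6], including locally testable ones [7], [8]. There are also fault-tolerance schemes against an almost linear number [9] and a constant fraction [10] of adversarial errors.

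The simplest way to compute on encoded data is to apply constant-depth unitary circuits that preserve the code, since each such circuit increases the weight of an error by at most a constant factor. Can gates of this kind be universal?

For stabilizer codes, the known results point to a negative answer. The gates transversal for one fixed partition into correctable sets form a finite group [11]. Geometrically local constant-depth gates on topological stabilizer codes lie in a finite level of the Clifford hierarchy [12]. Related restrictions hold without geometry when the logical operators have sufficiently disjoint representatives [13], [14]. Accordingly, the standard universal schemes use measurements with feed-forward [15], [9], or circuits whose depth grows with the code [16]. Universal constant-depth gates are known for Turaev–Viro codes [17], but these are not stabilizer codes and their distance is far from linear.

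Codes of linear distance have bounded disjointness, so the arguments of [13], [14] do not settle the question for them. We settle it positively. Our main result gives good stabilizer codes, of any rate below one, on which the transversal gates of just *two* partitions are universal. By [11], two is the smallest possible number. To our knowledge, no good quantum codes with a universal set of constant-depth gates were known before.

The proof follows the pattern of Dinur's gap amplification [18] and uses several other known ideas. The distance is amplified by distributing symbols along an expander, as in the work of Alon, Edmonds, and Luby [19]. Each symbol is first shared among many locations, as in multiparty computation [20] and in the recent quantum gap amplification of [21]. Inside a product code we change one direction at a time while the others protect the data, an idea of Spielman [22] that is used in the quantum setting in [9]. The new ingredient is a way to trade the depth of a logical gate for distance, and then to recover the distance at a smaller cost in depth. Repeating this exchange makes the depth and the relative distance constant simultaneously.

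Two limitations should be stated. Our codes are not LDPC, and we do not treat noisy syndrome extraction. Whether good LDPC codes can have universal constant-depth gates remains open.

## II. Definitions and Main Results

We ignore global phases, and all logarithms are binary. An *encoder* with $\kappa$ logical qubits and length $n$ is an isometry $E\colon\psi\mapsto C(\psi\otimes|0\rangle^{\otimes(n-\kappa)})$, where $C$ is a Clifford unitary. Its image is a *stabilizer code* of rate $\kappa/n$. A unitary $U$ *implements* $\bar U$ if $UE=E\bar U$. The *distance* of $E$ is the least weight of a Pauli operator that implements a non-scalar operator.

We write $E\simeq E'$ if $E'=PE$ for a Pauli operator $P$. This holds exactly when $E$ and $E'$ have the same stabilizer and the same logical Pauli operators up to signs. Such encoders have equal distance.

A *Clifford layer* is a product of one- and two-qubit Clifford gates with disjoint supports. In a *layer* we also allow the three-qubit gate $\mathrm{CCZ}$.

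**Definition 1** (transversal gate). Given a partition of the physical qubits of a code, a *transversal gate* for this partition is a unitary that preserves the code and is a tensor product of unitaries on the parts.

**Theorem 2.** *For every $R\in(0,1)$ and $\gamma>0$ there exist $\delta>0$ and an infinite family of qubit stabilizer codes of length $N$, rate at least $R$, and distance at least $\delta N$ with the following property. Each code has two partitions of its qubits into sets of size at most $6$ such that every layer on the logical qubits is implemented by a product of at most $N^\gamma$ gates, each transversal for one of the two partitions. The codes, the partitions, and the products can be computed in time polynomial in $N$.*

The transversal gates in the proof are circuits of Clifford and $\mathrm{CCZ}$ gates of bounded depth. The Clifford group together with any non-Clifford gate generates a dense subgroup [23], so we obtain the following.

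**Corollary 3.** *There is an absolute constant $c$ such that, for every $R<1$, there are stabilizer codes of rate at least $R$ and linear distance whose code-preserving circuits of depth $c$ generate a dense subgroup of the projective unitary group of the code space.*

## III. Proof of the Main Result

### A. Frames and Systems

By *cells* we mean disjoint sets of at most three qubits. A *phase layer* on given cells is a tensor product of diagonal $\pm1$ matrices, one for each cell.

A Clifford circuit $F=V_\tau\cdots V_1$ with Clifford layers $V_i$ is *$d$-safe* for $E$ if all the encoders $V_i\cdots V_1E$, $0\le i\le\tau$, have distance at least $d$.

**Definition 4** (system). A *frame* for $E$ is a Clifford circuit $F$ on its physical qubits together with a choice of cells. A *gate of this frame* is a code-preserving unitary of the form $F^{-1}P\Phi F$, where $P$ is a Pauli operator and $\Phi$ is a phase layer on the cells.

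A *$\Lambda$-system of cost $L$* is an encoder of length $n$ with at least three logical qubits, together with at most $\Lambda$ frames, such that:

1. every frame has depth at most $\Lambda$ and is $(n/\Lambda)$-safe;
2. every logical layer is implemented by a product of at most $L$ gates of these frames.

One frame may have exponentially many gates. This is what allows a bounded number of frames to address all logical qubits.

All our distance bounds come from the usual concatenation argument.

**Lemma 5.** *Let $E=E_2E_1$, where $E_2$ is a tensor product of encoders of distance at least $d$, and let a Pauli operator $P$ preserve the image of $E$. Then $PE_2=E_2P'$ for a Pauli operator $P'$ preserving the image of $E_1$. Moreover, $P'$ is trivial on the inputs of every factor of $E_2$ on which $P$ has weight less than $d$.*

*Proof.* The stabilizer of $E$ contains the stabilizer of each factor of $E_2$. Hence the restriction of $P$ to a factor implements a Pauli operator on that factor, which is scalar if the restriction has weight less than $d$. The product $P'$ of these operators preserves the image of $E_1$ because $E_2$ is injective. ∎

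### B. Proof Outline of Theorem 2

We first *unroll* a $\Lambda$-system by placing side by side all the codes that occur along its frames. Neighboring codes differ by one layer, so their contents can be exchanged in constant depth. This produces the two partitions, at the price of relative distance $\Lambda^{-4}$ (Lemma 8). It therefore suffices to construct arbitrarily long systems with bounded $\Lambda$.

For this we use products of $m$ codes of length about $k$. They store $k^m$ qubits, and every operation we need has depth $k^{O(1)}$ and keeps the relative distance above $k^{-O(1)}$. The exponents do not depend on $m$ (Lemma 10).

We then encode many copies of the unrolled code by two levels of these product codes, connected by an expander. The expander reduces the density of errors by a factor $k^{\Omega(m)}$. For large $m$ this compensates for the distance $\Lambda^{-4}$ even when $k$ is a small power of $\Lambda$, and we get a $\sqrt\Lambda$-system (Lemma 11). Iterating brings $\Lambda$ down to a constant, and the losses in rate form a geometric series.

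### C. Unrolling a System

Let $G$ be the four-qubit Clifford gate that replaces each bit by the sum of the other three. It was observed by Gottesman [24] that this gate is transversal on every stabilizer code.

**Lemma 6.** *For every encoder $E$ of length $n$ with $\kappa$ logical qubits, $G^{\otimes n}E^{\otimes4}\simeq E^{\otimes4}G^{\otimes\kappa}$. Both $G$ and the two-qubit swap are conjugate to a single $\mathrm{CZ}$ gate by Clifford unitaries.*

*Proof.* The binary matrix $g$ of $G$ is a symmetric involution. Hence $G^{\otimes n}$ acts on the space $\mathbb F_2^4\otimes\mathbb F_2^{2n}$ of unsigned Pauli operators as $g\otimes\mathrm{id}$. This map preserves the stabilizer of $E^{\otimes 4}$ and acts in the same way on the logical operators.

The matrices of $G$ and of the swap have the form $x\mapsto x+\varphi(x)u$ with $\varphi(u)=0$. Each is therefore conjugate in the general linear group to the matrix of a $\mathrm{CNOT}$, and $\mathrm{CNOT}$ is conjugate to $\mathrm{CZ}$. ∎

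We use two standard facts about routing [25]. First, every permutation of $\mathbb F_2^b$ is a product of $2b-1$ stages, each of which exchanges some pairs of points that differ in one prescribed coordinate. The sequence of coordinates does not depend on the permutation. Second, every permutation of a rectangular grid is a product of three permutations acting within rows, columns, and rows. Recall also that every permutation is a product of two involutions.

**Lemma 7.** *Consider $2^b\ge4$ blocks of $\kappa\ge3$ qubits, indexed by $\mathbb F_2^b$. Every layer on these qubits is a product of $O(b)$ operations of the following two kinds:*

*(a) a layer in which every gate lies inside a block;*

*(b) for some $i<b$, the gate $G^{\otimes\kappa}$ applied to every quadruple of blocks that differ only in the coordinates $i$ and $i+1$.*

*Proof.* For a Hermitian Pauli operator $P$, put $\mathsf R(P)=\exp(\mathrm i\pi P/4)$. Number the blocks of a quadruple by $1,\dots,4$. Fix a position $p$ and a spare position $p'\ne p$.

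Conjugating the one-qubit gate $\mathsf R(Z_p^{(1)})$ by (b) gives $\mathsf R(Z_p^{(2)}Z_p^{(3)}Z_p^{(4)})$. A further conjugation by (a) gives $\mathsf R(X_p^{(2)}Z_{p'}^{(3)}Z_p^{(4)})$. These two Pauli operators anticommute, so conjugating one rotation by the other gives
$$\mathsf R\big(\pm Y_p^{(2)}Z_p^{(3)}Z_{p'}^{(3)}\big).$$
Operations (a) turn this into $\mathsf R(Z_p^{(2)}Z_p^{(3)})$, and then into $\mathrm{CZ}$ between the blocks $2$ and $3$ at position $p$.

The same sequence can be run simultaneously for any set of at most $\kappa/2$ positions with distinct spare positions outside the set. This set may be chosen separately in each quadruple, and the numbering of the blocks is arbitrary. Thus any collection of swaps between equal positions of blocks adjacent in one coordinate costs $O(1)$ operations. By the routing facts, every permutation of the qubits costs $O(b)$ operations.

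Finally, a block can hold $\lfloor\kappa/3\rfloor\ge\kappa/5$ gates. Split the given layer into five batches. For each batch, move every gate into a block, apply (a), and move the qubits back. ∎

**Lemma 8.** *Let $\Lambda$ be sufficiently large. From a $\Lambda$-system of length $n$ and cost $L$ one can construct an encoder $E^\sharp$ of the same rate, length $n^\sharp\in[n,\Lambda^3n]$, and distance at least $n^\sharp/\Lambda^4$. It has four frames of depth bounded by an absolute constant, and two partitions into sets of size at most $6$. Every logical layer is implemented by at most $\Lambda^7L$ gates of these frames, each transversal for one of the partitions.*

*Proof.* Let $E$ be the encoder of the system. Start a list with four copies of $E$. For each frame $V_\tau\cdots V_1$, where we may assume $\tau\ge1$, put $E_i=V_i\cdots V_1E$ and append
$$E_1,\ \dots,\ E_\tau,\ E_\tau,\ E_{\tau-1},\ \dots,\ E_1,\ E.$$
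Append further copies of $E$ until the length $T$ of the list is a power of two. Then $T\le\Lambda^3$. Let $E^\sharp$ be the tensor product of the list, and call its factors *blocks*. Its distance is at least $n/\Lambda\ge n^\sharp/\Lambda^4$.

We use three kinds of gates.

- If two consecutive encoders are $E'$ and $VE'$ for a Clifford layer $V$, then $(1\otimes V)\,\mathrm{SWAP}^{\otimes n}\,(1\otimes V^{-1})$ exchanges their logical contents.
- If $F^{-1}P\Phi F$ is a gate of an original frame, then $P\Phi$ implements the same logical operator on the first copy of the corresponding $E_\tau$.
- On the first four blocks, $G^{\otimes n}$ followed by a Pauli operator implements $G^{\otimes\kappa}$.

By Lemma 6, these are gates of four frames of bounded depth: one for the even exchanges, one for the odd exchanges, and one for each of the other two kinds.

For two consecutive blocks related by $V$, form parts by taking the support of each gate of $V$, and each idle qubit, in both blocks. For the two copies of an encoder $E_\tau$, use the cells of the frame in place of the supports of gates. The first partition consists of the quadruples of equal positions in the first four blocks and of the parts for the pairs $(5,6),(7,8),\dots$. The second consists of the parts for $(4,5),(6,7),\dots$ and of singletons. All parts have size at most $6$, and each of our gates is transversal for one of the partitions.

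The content of any block can be moved to any other block by at most $T$ exchanges. Hence operation (a) of Lemma 7 costs $O(T^2L)$ gates, and operation (b) costs $O(T^2)$ gates. A logical layer therefore costs $O(T^2L\log T)\le\Lambda^7L$ gates. ∎

### D. Safe Circuits on Product Codes

We need two kinds of component codes. The first has transversal Clifford gates, and the second has addressable phase gates. They are variants of polynomial codes [26], [27] and are constructed in the Appendix.

**Lemma 9.** *For every sufficiently large power of two $k$, there are encoders $\mathsf S,\mathsf M_1,\mathsf M_2,\mathsf M_3$, each with $k$ logical qubits and distance at least $k/(4\log^2k)$, such that:*

*(a) $\mathsf S$ has length $\ell\le k(1+2/\log k)$, and $g^{\otimes\ell}\mathsf S^{\otimes r}\simeq\mathsf S^{\otimes r}g^{\otimes k}$ for every $r$-qubit Clifford gate $g$.*

*(b) The encoders $\mathsf M_a$ have a common length $\ell'\in[\ell,k\log^4k]$. On $\mathsf M_1\otimes\mathsf M_2\otimes\mathsf M_3$, every phase layer on the triples of equal logical positions is implemented by a phase layer on the triples of equal physical positions. If the former consists of $\mathrm{CZ}$ gates between the first two codes, then so does the latter.*

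Fix $m\ge2$. In the rest of the proof, $k$ is sufficiently large in terms of $m$, and implicit constants may depend on $m$. Put
$$A=k^m,\qquad \Delta=A/k^2.$$

Given encoders $E_1,\dots,E_m$ with $k$ logical qubits each, let $[E_1,\dots,E_m]$ be the following encoder of the grid $[k]^m$. It applies $E_1$ to every line in direction $1$, then $E_2$ to every line in direction $2$ of the resulting grid, and so on.

Its distance is at least the product of the distances of the $E_j$. Indeed, before the last step, a nontrivial logical operator is nontrivial on one of the $k$ slices with fixed last coordinate. The qubits of this slice lie on distinct lines in direction $m$, and the bound follows from Lemma 5 by induction. In particular, if all but at most one of the $E_j$ come from Lemma 9, then the distance is at least
$$\big(k/(4\log^2k)\big)^{m-1}\ge\Delta. \tag{1}$$

We call $[\mathsf S,\dots,\mathsf S]$ an *array*. A *register* consists of $s$ arrays, where $k^3\le s\le2k^3$, and a *workspace* of $k^2A$ triples of qubits in the state $|0\rangle$.

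**Lemma 10.** *(i) Every Clifford layer on the logical qubits of one or two registers is implemented by a $\Delta$-safe circuit of depth at most $k^{10}$.*

*(ii) Let $1\le r\le k$, and choose at most $rA$ cells among the logical qubits of a register. There is a $\Delta$-safe circuit of depth at most $k^{11}$ after which every phase layer on these cells is implemented by a phase layer on the first $rkA$ triples of the workspace.*

*Proof.* We work up to $\simeq$ and add one layer of Pauli corrections at the end.

**Step 1: Changing one factor.** Consider $[E_1,\dots,E_m]$ with all factors from Lemma 9 and $E_{j+1}=\dots=E_m=\mathsf S$. Apply a Clifford gate $g$ to the same coordinates of every physical line in direction $j$. By Lemma 9(a), this operation passes through the last $m-j$ encoding steps, so it replaces $E_j$ by $gE_j$.

We can also pad $E_j$ with qubits in the state $|0\rangle$. To do so, we prepare in the workspace additional slices of zeros encoded in the last $m-j$ directions. This takes depth $O(k^3)$ and does not affect the distance, because these slices carry no logical qubits.

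Two encoders with $k$ logical qubits and a common length at most $\ell'$ differ by a Clifford circuit with $O(\ell'^2)\le k^3$ gates. Thus we can replace $E_j=\mathsf S$ by any encoder of length between $\ell$ and $\ell'$ in depth $O(k^3)$. This circuit is $\Delta$-safe by (1). We use it in two ways.

- Taking $j=1,\dots,m$ in this order, we convert an array into $[\mathsf M_a,\dots,\mathsf M_a]$. This needs only $\ell'^m\le kA$ qubits.
- For a permutation $\pi$ of $[k]$, replacing $E_j=\mathsf S$ by $\mathsf S\pi$ applies $\pi$ to the $j$-th coordinate of the logical grid. Identifying $[k]^m$ with a binary cube, we can therefore flip any one address bit of all logical qubits of an array.

**Step 2: Gates at equal positions.** Consider three arrays. By Lemma 9(a), we can apply the same three-qubit Clifford gate at all logical positions in constant depth.

The property in Lemma 9(b) passes to the encoders $[\mathsf M_a,\dots,\mathsf M_a]$, one direction at a time. Hence we can apply $\mathrm{CZ}$ between the first two arrays at any chosen set of positions: convert both arrays, apply one layer of $\mathrm{CZ}$ gates, and convert back.

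Conjugating by gates applied at all positions, we can apply any Clifford conjugate of $\mathrm{CZ}$ at the chosen set. The three-qubit Clifford group modulo Pauli operators is the simple group $\mathrm{Sp}_6(\mathbb F_2)$, so these conjugates generate it. Treating its elements one at a time, we can apply arbitrary position-dependent three-qubit Clifford gates by a $\Delta$-safe circuit of depth $O(k^3)$.

**Step 3: Permutations.** Take two data arrays and prepare a helper array of zeros in the workspace. The $2A$ data qubits are indexed by a binary cube. A routing stage for the bit that selects the array is covered by Step 2.

For any other address bit $e$, let $U$ contain one point of each pair to be exchanged in a given array. Swap this array with the helper on $U$, flip $e$ in the helper, swap on $U+e$, flip $e$ again, and swap on $U$. This exchanges the required pairs and restores the helper. Hence every permutation of the $2A$ qubits takes depth $O(k^3\log k)$.

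**Step 4: Conclusion.** For (i), split the layer into at most $16k^6$ layers, each involving at most two arrays. For each of them, bring the qubits of every gate to equal positions, apply Step 2, and undo the permutation. The total depth is $O(k^9\log k)\le k^{10}$.

For (ii), apply (i) to two layers of swaps, so that every cell occupies a single position in one of $r$ triples of arrays. Swap each of these triples of arrays into its own $kA$ triples of the workspace. There, convert the $a$-th array of the triple into $[\mathsf M_a,\dots,\mathsf M_a]$, and use Lemma 9(b). ∎

### E. Amplification

There are absolute constants $D$ and $\lambda<1$ such that on every finite set one can efficiently construct a $D$-regular multigraph whose nontrivial normalized eigenvalues are at most $\lambda$ in absolute value [18], [28]. Its adjacency matrix is a sum of $D$ permutation matrices. Fix $\alpha\in(0,1]$ with $\lambda^2\le D^{-\alpha}$.

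The next lemma is the main step of the construction.

**Lemma 11.** *For every integer $m\ge300/\alpha$ there is a constant $C$ such that the following holds for all sufficiently large $\Lambda$. A $\Lambda$-system of cost $L$ can be transformed into a $\sqrt\Lambda$-system of cost at most $\Lambda^8L$. The rate is multiplied by at least $1-C/\log\Lambda$, and the length is multiplied by a factor between $(\Lambda^{1/70}/2)^m$ and $\Lambda^m$.*

*Proof.* Let $k$ be the power of two with $\Lambda^{1/70}/2<k\le\Lambda^{1/70}$. Apply Lemma 8. Let $V$ be the set of physical qubits of $E^\sharp$, and put $n=|V|$. We take $M=k^3A$ copies of $E^\sharp$ and call the $M$ copies of a qubit $v\in V$ the *site* $v$.

**Step 1: Frames on the sites.** A *site layer* is a Clifford layer for which there is a matching on $V$ such that every gate lies within a site or within a matched pair of sites. We define frames for $(E^\sharp)^{\otimes M}$ that consist of at most $c$ site layers, where $c$ is an absolute constant. Every cell will lie in one site, and every site will contain at most $A$ cells.

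Divide the copies into $k^3$ groups of size $A$. For each group and each of the four frames of $E^\sharp$, apply the circuit of that frame to all copies in the group. Then gather each cell in one of its sites by two layers of swaps with qubits of two other groups.

Next, index the copies by a binary cube. For each operation (b) of Lemma 7, divide its quadruples of copies into groups of $A$ quadruples. For each group, take the frame from Lemma 6 that turns $G$ into $\mathrm{CZ}$ on these quadruples at every site.

This gives at most $k^4$ frames. Operation (b) costs at most $k^3$ of their gates. For operation (a), each copy needs its own sequence of at most $\Lambda^7L$ gates. By inserting identities, we may assume that all these sequences cycle through the four frames in the same order, so (a) costs at most $4k^3\Lambda^7L$ gates. By Lemma 7, a logical layer costs $O(k^3\Lambda^7L\log k)\le\Lambda^8L$ gates.

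**Step 2: The new code.** Encode every site in a register with $k^3$ arrays. Call its $K_1=k^3\ell^m+3k^2A$ qubits the *shares* $(v,j)$, $j\in[K_1]$.

Choose $t$ with $D^t\le A<D^{t+1}$. Each of the $D^t$ words of length $t$ in the permutations of the expander on $V$ defines a permutation of $V$. Assign a word $\pi_j$ to each index $j$ so that the three indices of each workspace triple get the same word, and each word is used at most $2K_1/D^t$ times. This is possible since $K_1/D^t\ge k^3$.

We now regard $V$ also as a set of *locations*, each with $K_1$ *slots*. The share $(v,j)$ rests in slot $j$ of the location $\pi_j(v)$. Pad the slots of each location with zeros and encode them in a register with $\lceil K_1/A\rceil$ arrays. Let $K_2$ be the length of this register. Since $\ell^m\le A(1+2/\log k)^m$, we have
$$M\le K_1\le K_2\le M\big(1+O(1/\log k)\big)\le2M.$$
The new code has length $nK_2$, which gives the claims about rate and length.

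**Step 3: The new frames.** We simulate each frame from Step 1. Lemma 10(i) replaces each site layer by at most $k^{10}$ Clifford layers on the shares. We then apply Lemma 10(ii) with $r=1$ at every site. This gives at most $2k^{11}$ *share layers* in total. In each of them, a gate joins shares of one site or of two matched sites.

A share layer is executed in small portions. Divide $[K_1]$ into at most $32k^5$ groups of size at most $\Delta/16$. For every pair of groups, possibly equal, let $J$ be their union, so that $|J|\le\Delta/8$, and do the following.

1. Move every share $(v,j)$ with $j\in J$ to the location $v$ by undoing the word $\pi_j$ letter by letter.
2. Apply the gates of the share layer that have all their indices in $J$ and have not yet been applied.
3. Move the shares back.

For one letter position and one of the $D$ permutations, all the slots concerned can be moved together by two layers of swaps between matched locations. Thus a share layer becomes at most $(32k^5)^2(4Dt+1)\le k^{11}$ layers on the slots, each acting within single locations or matched pairs of locations. We execute each of them by Lemma 10(i).

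At the end, the relevant cells are the first $kA$ workspace triples of each site. The three shares of such a triple rest in one location, and each location holds $kA$ of these triples. We apply Lemma 10(ii) with $r=k$ at every location.

The resulting frame has depth at most $2k^{32}+k^{11}\le\sqrt\Lambda$. By the two applications of Lemma 10(ii), every phase layer on the cells from Step 1 is implemented by a phase layer on the physical cells. Pauli operators are implemented by Pauli operators. Hence every gate from Step 1 gives a gate of the new frame with the same logical action.

**Step 4: The new frames are safe.** At every moment of a new frame, the current encoder is a composition of four maps:

- $(E^\sharp)^{\otimes M}$, followed by at most $c$ site layers;
- a tensor product, over sites or pairs of sites, of encoders of distance at least $\Delta/2$;
- a placement of the shares in slots, in which every share with index outside a set $J$ of size at most $\Delta/8$ is at rest;
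- a tensor product, over locations or pairs of locations, of encoders of distance at least $\Delta$.

The factor $1/2$ accounts for a partly executed share layer, which at most doubles the weight of a Pauli operator.

Put $\beta=1/(32k^5)$, and let $P$ be a code-preserving Pauli operator of weight at most $\beta\Delta n/4$. By Lemma 5, it induces an operator on the slots supported on a set $B$ of at most $\beta n/2$ locations.

Call a site $v$ *heavy* if $\pi_j(v)\in B$ for at least $\Delta/8$ indices $j$. Let $p(v)$ be the fraction of all words of length $t$ that send $v$ into $B$. For a heavy site, $p(v)\ge\Delta/(16K_1)\ge\beta$. The eigenvalue bound gives
$$\sum_{v\in V}\big(p(v)-|B|/n\big)^2\le\lambda^{2t}|B|.$$
Hence the number of heavy sites is at most $4\lambda^{2t}|B|/\beta^2\le2\lambda^{2t}n/\beta$.

A site or matched pair that contains no heavy site has fewer than $2\cdot\Delta/8+2|J|\le\Delta/2$ shares in $B$. Apply Lemma 5 again and undo the site layers, each of which at most doubles the number of affected sites. We find that $P$ induces a code-preserving operator on $(E^\sharp)^{\otimes M}$ supported on at most
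$$2^{c+2}\lambda^{2t}n/\beta\le2^{c+7}k^5(D/A)^\alpha n\le2^{c+7}Dk^{-295}n$$
sites. Since $\Lambda^4<(2k)^{280}$, this is less than $n/\Lambda^4$. In every copy the weight is therefore below the distance of $E^\sharp$, so $P$ implements a scalar.

Thus the relative distance is always at least
$$\frac{\beta\Delta}{4K_2}\ge\frac1{256k^{10}}\ge\frac1{\sqrt\Lambda}.$$
There are at most $k^4\le\sqrt\Lambda$ frames, so we have a $\sqrt\Lambda$-system. ∎

We can now prove the main theorem.

*Proof of Theorem 2.* Fix an integer $m\ge\max(300/\alpha,\,1200/\gamma)$. Choose $\Lambda_*$ large enough for Lemmas 8 and 11 and such that $C/\log\Lambda_*\le1-R$.

Start with the identity encoder on three qubits. Take one frame for each element of $\mathrm{Sp}_6(\mathbb F_2)$, with all three qubits as its cell. The gates of these frames include the Pauli operators, $\mathrm{CCZ}$, and all Clifford conjugates of $\mathrm{CZ}$. Since $\mathrm{Sp}_6(\mathbb F_2)$ is simple, this is a $\Lambda$-system of rate $1$ and constant cost $L_0$ for every sufficiently large $\Lambda$.

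For a large integer $r$, put $\Lambda_i=\Lambda_*^{2^{r-i}}$ and apply Lemma 11 with $\Lambda=\Lambda_0,\dots,\Lambda_{r-1}$. We obtain a $\Lambda_*$-system of rate at least
$$1-\sum_{i<r}\frac{C}{2^{r-i}\log\Lambda_*}\ge R.$$
Apply Lemma 8 to it. The resulting code has relative distance at least $\delta=\Lambda_*^{-4}$ and has the two required partitions. A logical layer costs at most
$$L_0\Lambda_*^7\prod_{i<r}\Lambda_i^8\le L_0\Lambda_0^{16}$$
transversal gates. The length satisfies $N\ge(\Lambda_0^{1/70}/2)^m$, so this cost is at most $N^\gamma$ for all large $r$.

Every step uses only linear algebra, explicit expanders, and routing. The lengths and the number of recursive calls grow by a factor $\Lambda_i^{O(1)}$ at step $i$, so the total running time is polynomial in $N$. ∎

**Remark 12.** The final code is a tensor product of a bounded number of good codes, and consecutive factors differ by one Clifford layer. Theorem 2 can thus be read as saying that unitary code switching of constant depth, among a constant number of good codes, suffices for universality.

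## Appendix: The Component Codes

Here we prove Lemma 9.

*Proof of (a).* Let $f$ be the power of two in $[\log k,2\log k)$, and put $k_0=k/f$ and $d=k/f^2$. Choose disjoint sets $\Omega_0,\Omega_1\subseteq\mathbb F_{2^f}$ of sizes $k_0$ and $k_0+2d$, and let $\Omega$ be their union. For $x\in\Omega$, define $v_x$ by
$$v_x^2=\prod_{y\in\Omega\setminus\{x\}}(x-y)^{-1}.$$
By Lagrange interpolation, $\sum_{x\in\Omega}v_x^2P(x)=0$ whenever $\deg P\le|\Omega|-2$. Hence the code
$$\{(v_xP(x))_{x\in\Omega}:\deg P<k_0+d\}$$
is self-dual. Expanding its symbols in a trace-orthonormal basis [29] gives a binary self-dual code $\mathcal D\subseteq\mathbb F_2^k\oplus\mathbb F_2^\ell$, where $\ell=k(1+2/f)$.

The projection of $\mathcal D$ to $\mathbb F_2^k$ is onto. Choose $L_i$ with $(e_i,L_i)\in\mathcal D$, and let $S=\{y:(0,y)\in\mathcal D\}$. Then $\langle L_i,L_j\rangle=\delta_{ij}$, the space $S$ is orthogonal to itself and to every $L_i$, and $\ell-2\dim S=k$.

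Let $\mathsf S$ be the encoder with stabilizers $X^y,Z^y$ for $y\in S$ and logical operators $X^{L_i},Z^{L_i}$. A nonzero polynomial of degree less than $k_0+d$ has more than $d$ nonzero values on $\Omega_1$, so the distance exceeds $d\ge k/(4\log^2k)$.

On $r$ blocks, the unsigned stabilizer is $\mathbb F_2^{2r}\otimes S$, and the logical operator $p\otimes e_i$ is represented by $p\otimes L_i$. A transversal Clifford gate acts only on the factor $\mathbb F_2^{2r}$. This gives $g^{\otimes\ell}\mathsf S^{\otimes r}\simeq\mathsf S^{\otimes r}g^{\otimes k}$. ∎

*Proof of (b).* Let $h=\log(8k)$, and split $\mathbb F_{2^h}$ into a set $\Omega_0$ of size $k$ and a set $\Omega_1$ of size $7k$. The physical positions are the tuples $(x,i_1,i_2,i_3)\in\Omega_1\times[h]^3$, so $\ell'=7kh^3$.

The encoder $\mathsf M_a$ maps $u\in\mathbb F_2^{\Omega_0}$ to a uniform superposition over the polynomials $P$ of degree less than $2k$ with $P|_{\Omega_0}=u$. In the basis state for $P$, the position $(x,i_1,i_2,i_3)$ holds the $i_a$-th bit of $P(x)$ in a fixed basis of the field. This is a CSS encoder.

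A nontrivial $X$-type logical operator corresponds to a nonzero polynomial and has weight greater than $5k$. The polynomials vanishing on $\Omega_0$ take arbitrary values at any $k$ points of $\Omega_1$, so a code-preserving $Z$-type operator of weight at most $k$ is trivial. Thus the distance exceeds $k$.

A logical phase layer multiplies $|u_1,u_2,u_3\rangle$ by $(-1)^\theta$, where
$$\theta=\sum_{\omega\in\Omega_0}\ \sum_{I\subseteq\{1,2,3\}}g_I(\omega)\prod_{a\in I}u_a(\omega),\qquad g_I(\omega)\in\mathbb F_2.$$
Extend each $g_I$ to a polynomial of degree less than $k$. If $P_a$ encodes $u_a$, then $Q=\sum_Ig_I\prod_{a\in I}P_a$ has degree less than $7k$. By interpolation, there are constants $c_x$, independent of $Q$, such that
$$\theta=\sum_{\omega\in\Omega_0}Q(\omega)=\sum_{x\in\Omega_1}c_xQ(x).$$

Apply an $\mathbb F_2$-linear map $\varphi\colon\mathbb F_{2^h}\to\mathbb F_2$ with $\varphi(1)=1$. We get $\theta=\sum_x\varphi(c_xQ(x))$. Each summand is a sum of monomials containing at most one bit of each of $P_1(x),P_2(x),P_3(x)$. The bits of such a monomial occur together at one physical position, so $(-1)^\theta$ is a phase layer on the physical triples. If only $g_{\{1,2\}}$ is nonzero, then every monomial is a product of a bit of $P_1(x)$ and a bit of $P_2(x)$, and this layer consists of $\mathrm{CZ}$ gates. ∎
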